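\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ev}[1]{\underline{#1}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title[Maximal smoothing for bilinear averages]{Maximal smoothing for bilinear averages over analytic families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

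\begin{document}
\begin{abstract}
We determine which real analytic families of plane curves, with any
number of parameters, give a bilinear maximal operator satisfying a
power translation-continuity estimate. The only obstruction is a
one-parameter subfamily of level curves of a sum $F(u)+G(v)$. In its
absence the estimate holds with respect to every Frostman measure,
however small its dimension. This contains Wei's theorem on the
bilinear circular maximal operator and Christ's trilinear smoothing
inequality. We deduce it from a smoothing theorem for an arbitrary
probability measure on smooth curves, whose only geometric hypothesis
is that the Thomsen figure of web geometry rarely closes. The main
step is a growth theorem for sets of diffeomorphisms near the identity.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d\times\R^{d'}$ be open, where $d\geq1$ and
$d'\geq0$, let $J$ be an open interval, and let
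$\gamma=(\gamma_1,\gamma_2):\Omega\times J\to\R^2$ be real analytic.
We write $z=(x,t)$ for a point of $\Omega$ and assume that none of the
functions $\gamma_i(z,\cdot)$ is constant. For
$\chi\in C_c^\infty(\Omega\times J)$ put
\begin{equation}\label{eq:average}
 \A_t(f,g)(x)=\int f(\gamma_1(x,t,s))\,g(\gamma_2(x,t,s))\,\chi(x,t,s)\,ds,
 \qquad \M(f,g)=\sup_t|\A_t(f,g)|.
\end{equation}
Let $\tau_hf=f(\cdot-h)$. For the circles $(x-t\cos s,x-t\sin s)$,
Wei \cite{Wei} showed that $\M((I-\tau_h)f,g)$ has norm $O(|h|^\eta)$,
answering a question of Borges \cite[Question~6.3]{Borges}. The proof
depends on the irreducibility of a quartic attached to two circles.
We ask for which families such an estimate is true.

Call the family \emph{resonant} if there are an analytic arc
$z(\theta)=(x(\theta),t(\theta))$ in $\Omega$ with $x(\theta)$
nonconstant, an open interval $J'\subset J$, and nonconstant real
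analytic functions $F,G$ on intervals such that
\begin{equation}\label{eq:resonance}
 F(\gamma_1(z(\theta),s))+G(\gamma_2(z(\theta),s))
 \quad\text{does not depend on }s\in J'.
\end{equation}
An \emph{$\alpha$-Frostman measure} is a probability measure $\mu$
with $\sup_{x,r}r^{-\alpha}\mu(B(x,r))<\infty$.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item[(a)] The family $\gamma$ is not resonant.
\item[(b)] For every $\chi$ and every $\alpha>0$ there is $\eta>0$ such
that, for each $\alpha$-Frostman measure $\mu$ on $\R^d$,
\begin{equation}\label{eq:main}
 \int\bigl[\M((I-\tau_h)f,g)+\M(f,(I-\tau_h)g)\bigr]\,d\mu
 \leq C|h|^\eta\norm f_\infty\norm g_\infty
\end{equation}
with $C$ independent of $f,g,h$.
\end{enumerate}
If $d=1$ and the family is resonant, then for some $\chi$ the estimate
fails already for Lebesgue measure on an interval, even with $|h|^\eta$
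replaced by an arbitrary modulus of continuity.
\end{theorem}

For $d=1$, $d'=0$ and Lebesgue measure, this is the trilinear
smoothing inequality of Christ \cite{Christ}; see also \cite{CZ}.
Theorem~\ref{thm:main} allows in addition a supremum over any number
of parameters, and a measure of arbitrarily small dimension. As far as
we know, the second feature is new even without a supremum. It cannot
be extended to $\alpha=0$, since a single curve produces no smoothing.
We do not compute $\eta$, and we do not treat more than two inputs.

Resonance can often be ruled out by looking at the points with a
horizontal or vertical tangent (Lemma~\ref{lem:tangent}).

\begin{corollary}\label{cor:examples}
The following families, with $x\in\R$, are not resonant:
\begin{enumerate}
\item[(i)] $(x,x)-t\Gamma(s)$, $t>0$, where $\Gamma$ is a regular
analytic parametrization of a simple closed curve symmetric about the
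origin;
\item[(ii)] $(x-t_1\cos s,\;x-t_2\sin s)$, $t_1,t_2>0$;
\item[(iii)] $(x-s,\;x-t_2s^2-\dots-t_ls^l)$, $(t_2,\dots,t_l)\neq0$.
\end{enumerate}
For each of them and each cutoff $\chi(t,s)$, if $p,q<\infty$ are
large enough and $1/r=1/p+1/q$, there is $\eta>0$ such that
\[
 \norm{\M((I-\tau_h)f,g)}_r+\norm{\M(f,(I-\tau_h)g)}_r
 \leq C|h|^\eta\norm f_p\norm g_q\qquad(|h|\leq1).
\]
\end{corollary}

The supremum can destroy smoothing. If $\Gamma$ is the unit circle
centered at $(k,k)$, $k\neq0$, then the estimate holds for each fixed
radius. It fails for the maximal operator, because the circles with
$x=tk$ are concentric.

The freedom in $\alpha$ gives a geometric consequence.

\begin{corollary}\label{cor:pins}
For every $\alpha>0$ there is $\epsilon>0$ with the following
property. If $A,B\subset\R$ are compact sets of Hausdorff dimension
greater than $1-\epsilon$, then
$\{(a-x)^2+(b-x)^2:a\in A,\ b\in B\}$ contains an interval for all $x$
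outside a set of Hausdorff dimension at most $\alpha$.
\end{corollary}

Behind Theorem~\ref{thm:main} is a result that needs neither
analyticity nor a finite-dimensional family. Let $\phi$ be a random
strictly monotone function on a random, possibly empty, interval
$I\subset[-1,1]$. For independent copies $\phi_0,\phi_1,\phi_2$ define
\begin{equation}\label{eq:Theta}
 \Theta(r)=\int_{-1}^1\PP\bigl(
 |\phi_1\phi_0^{-1}\phi_2(y)-\phi_2\phi_0^{-1}\phi_1(y)|\leq r\bigr)\,dy.
\end{equation}
Products denote compositions, and the event includes the requirement
that both are defined at $y$. Equality of the two compositions is
Thomsen's closure condition \cite{BB}. It holds whenever the three
graphs are level curves of one sum $F(u)+G(v)$ with $F,G$ strictly
monotone.

\begin{theorem}\label{thm:random}
For every $\kappa\in(0,1]$ there are $\sigma>0$ and $m,C<\infty$ with
the following property. Let $A,N\geq1$. Let $\phi$ be as above, and
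let $\chi$ be a random weight on $I$. Suppose that almost surely
$\norm\phi_{C^m}\leq A$, $|\phi'|\geq A^{-1}$ and
$\norm\chi_{C^1}\leq A$, and that
\[
 \Theta(r)\leq Ar^\kappa\qquad(r\geq N^{-1}).
\]
If $\widehat f$ is supported in $\{N\leq|\xi|\leq4N\}$, then
\begin{equation}\label{eq:random}
 \E\left|\int_If(\phi(y))g(y)\chi(y)\,dy\right|
 \leq CA^2N^{-\sigma}\norm f_\infty\norm g_\infty.
\end{equation}
\end{theorem}

The proof compares two counts. If \eqref{eq:random} fails, then $f$
correlates with $f\circ\Psi$ for many random words $\Psi$ of any fixed
length in the maps $\phi_1\phi_0^{-1}$. By decoupling, a function of
wavelength $\delta$ correlates in this way along at most about
$\delta^{-1}$ curves that are $\delta$-separated. The
Balog--Szemer\'edi--Gowers argument then produces a large set of maps
all of whose short words fit into about $\delta^{-1}$ balls of radius
$\delta$. On the other hand, we show that maps which rarely commute
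generate at least $\delta^{-1-c}$ separated words. To do so we pass to
vector fields and realize multiplication by iterated Lie brackets, so
that the sum-product theorem on the real line applies.

\subsection*{Related work}
Smoothing without a supremum goes back to Bourgain \cite{BRoth} for the
parabola and, in qualitative form, to Joly, M\'etivier, and Rauch
\cite{JMR}. Christ proved the general analytic trilinear inequality
\cite{Christ} and a quadrilinear one under auxiliary hypotheses
\cite{Christ4}. The role of continuity estimates in sparse domination
of bilinear spherical averages is developed in \cite{BFOPZ}.

From Wei \cite{Wei} we take the idea of composing two curves and
applying the multi-parameter local smoothing of Chen, Guo, and Yang
\cite{CGY} to $f\otimes\overline f$. Lemma~\ref{lem:count} is a
polynomial model case of that smoothing estimate, with the same proof.
We do not verify a cinematic curvature condition for the composed
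curves, and for general families it is false.

The scheme of random words, approximate groups, and growth is due to
Bourgain and Gamburd \cite{BG}. For M\"obius maps it leads to the
restricted spectral gap of Bourgain and Yehudayoff \cite{BY}. For simple
Lie groups see the product theorem of de Saxc\'e \cite{Saxce} and its
application in \cite{BISG}. Theorem~\ref{thm:random} and
Proposition~\ref{prop:growth} are counterparts of these results for
arbitrary smooth maps of an interval. The identity \eqref{eq:triple} is
known from the theory of identities of vector fields on the line
\cite{KOU}. Raz and Zahl \cite{RZ} proved a related dichotomy, with the
same exceptional functions, for the dimension of images of product sets.

\subsection*{Conventions}
For a polynomial, $\norm u$ is the supremum of $|u|$ on $[-1,1]$. For a
set $X$ of numbers or polynomials, $\N_r(X)$ is the least number of sets
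of diameter at most $r$ that cover it. Degrees will always be bounded in
terms of fixed parameters, and constants in $O(\cdot)$, $\lesssim$ and
$\asymp$ may depend on those parameters. If $r'\leq r$ and $Y$ has
diameter $O(r)$, then
\begin{equation}\label{eq:stack}
 \N_{r'}(X+Y)\gtrsim\N_r(X)\,\N_{r'}(Y).
\end{equation}
We identify a function $u$ with the vector field $u\,\partial_y$, so
that $[u,v]=uv'-u'v$. The Wronskian of three functions is $W(u,v,w)$.

\section{Two inputs from decoupling and sum-product theory}\label{sec:inputs}

\subsection{Counting correlated curves}
We use decoupling for the cone over the moment curve. It follows from
the theorem of Bourgain, Demeter, and Guth \cite{BDG} by the iteration
of Pramanik and Seeger \cite{PS}; see \cite{BGHS}. Let $j\geq1$ and
$p\geq j(j+1)$, and divide $[0,1]$ into $M$ equal intervals $K$. If
$F_K$ has Fourier support within distance $O(M^{-j})$ of
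$\{\xi(1,y,\dots,y^j):1\leq|\xi|\leq4,\ y\in K\}$, then
\begin{equation}\label{eq:decoupling}
 \Bigl\|\frac1M\sum_KF_K\Bigr\|_p^p
 \leq C_\epsilon M^{-j(j+1)/2+\epsilon}\,\frac1M\sum_K\norm{F_K}_p^p.
\end{equation}
For $j=1$ this follows from orthogonality and interpolation.

\begin{lemma}\label{lem:count}
Let $|f|,|g|\leq1$, let $\widehat f$ be supported in
$\{\delta^{-1}\leq|\xi|\leq4\delta^{-1}\}$, and let $0<\beta,\delta<1$.
The set of real polynomials $P$ of degree at most $l$ with
$\norm P\leq2$ and
\[
 \Bigl|\int_{-1}^1f(P(y))g(y)\,dy\Bigr|\geq\beta
\]
has $\delta$-covering number at most
$C_{l,\epsilon}\,\beta^{-C_l}\delta^{-1-\epsilon}$, for every $\epsilon>0$.
\end{lemma}
\begin{proof}
Put $p=l(l+1)$. Take a Schwartz function $\zeta$ on the coefficient
space $\R^{l+1}$ with Fourier support in the unit ball and with
$|\zeta|\geq1$ on $\{\norm P\leq3\}$. For an interval $K$ set
\[
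 F_K(P)=\frac{\zeta(P)}{|K|}\int_Kf(P(y))g(y)\,dy.
\]
Its Fourier support lies within distance one of the vectors
$\xi(1,y,\dots,y^l)$ with $y\in K$ and $\xi\in\operatorname{supp}\widehat f$.
Choose nondecreasing dyadic lengths $\ell_j\asymp\delta^{1/j}$ for
$1\leq j\leq l$, and $\ell_{l+1}=1$. Let $\Sigma_j$ be the mean of
$\norm{F_K}_p^p$ over the dyadic $K\subset[-1,1]$ of length $\ell_j$.
Clearly $\Sigma_1\lesssim1$.

On an interval of length $\ell_{j+1}$, use as coordinates the Taylor
coefficients of $P$ at its left endpoint, and freeze those of order
greater than $j$. After rescaling the interval to $[0,1]$ and the
frequency to $1$, the Fourier supports in the remaining variables lie
within $O(\delta\ell_{j+1}^{-j})$ of the cone of degree $j$. Thus
\eqref{eq:decoupling} applies with $M=\ell_{j+1}/\ell_j$. It gives
$\Sigma_{j+1}\lesssim\delta^{1/2-\epsilon}\Sigma_j$ for $j<l$, and
$\Sigma_{l+1}\lesssim\delta^{(l+1)/2-\epsilon}\Sigma_l$. Hence
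$\Sigma_{l+1}\lesssim\delta^{l-l\epsilon}$.

The integral in the statement is $O(\delta^{-1})$-Lipschitz in $P$. So
each member of a $\delta$-separated set of the given polynomials
contributes $\gtrsim\beta^p(\beta\delta)^{l+1}$ to $\Sigma_{l+1}$.
\end{proof}

\subsection{Filling an interval}
The second input is Bourgain's estimate for multiplicative convolutions
\cite[Theorem~7]{BSum}; see also \cite[Section~3]{B-Dy}. For each
$\kappa>0$ there are $k$ and $\epsilon_1>0$ with the following property.
Suppose $|\xi|$ is large and $Y_1,\dots,Y_k$ are independent copies of a
random variable $Y\in[1/2,1]$ with $\PP(Y\in K)\leq|K|^\kappa$ for all
intervals satisfying $|\xi|^{-1}\leq|K|\leq|\xi|^{-\epsilon_1}$. Then
$|\E e^{i\xi Y_1\cdots Y_k}|\leq|\xi|^{-\epsilon_1}$. We need a
standard consequence.

\begin{lemma}\label{lem:ring}
Given $\kappa,\epsilon\in(0,1)$, there are
$\epsilon'=\epsilon'(\kappa,\epsilon)\in(0,1)$ and $n$ such that the
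following holds for small $\delta$. If $S\subset[-1,1]$ and
$\N_r(S)\geq r^{-\kappa}$ for $\delta\leq r\leq\delta^{\epsilon'}$, then
every $\theta$ with $|\theta|\leq\delta^\epsilon$ is within $\delta$ of a
signed sum of at most $n$ nonempty products of at most $n$ elements of $S$.
\end{lemma}
\begin{proof}
Take $k,\epsilon_1$ for the exponent $\kappa/5$, and choose
$\epsilon'=2^{-j}\leq\epsilon\epsilon_1/4$. Let $X=X_0+\dots+X_j$, where
the $X_i$ are independent and $X_i$ is uniform on a maximal
$\delta^{2^{-i}}$-separated subset of $S$. Conditioning on all summands
but one shows that $\PP(X\in K)\lesssim|K|^{\kappa/4}$ for
$\delta^4\leq|K|\leq\delta^{\epsilon'}$.

Let $\Pi$ be a product of $k$ independent copies of $3(j+1)+X$, and let
$Z$ be a sum of a large fixed number of independent differences
$\Pi-\Pi'$. The constant terms cancel, so the values of $Z$ have the
required form. The characteristic function $\varphi$ of $Z$ is
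nonnegative. Bourgain's estimate, applied to $Y=(3(j+1)+X)/(4(j+1))$,
gives $\varphi(\xi)\leq\xi^{-2}$ for
$\delta^{-\epsilon/2}\leq|\xi|\leq\delta^{-3}$. With
$\Delta(x)=\delta^{-1}(1-|x|/\delta)_+$ we have
\[
 2\pi\,\E\Delta(Z-\theta)=\int\widehat\Delta(\xi)\varphi(\xi)\cos(\xi\theta)\,d\xi,
 \qquad 0\leq\widehat\Delta(\xi)\leq\min(1,4(\delta\xi)^{-2}).
\]
The integrand is nonnegative for $|\xi|\leq\delta^{-\epsilon/2}$ and is
bounded below on a fixed neighborhood of zero. The remaining
frequencies contribute $O(\delta^{\epsilon/2})$. Therefore
$\PP(|Z-\theta|<\delta)>0$.
\end{proof}

\section{The geometry of maps near the identity}\label{sec:growth}

\subsection{A nilpotent model}
Fix an integer $D$ and a formal variable $\lambda$. Let $G_D$ be the set
of expressions
\[
 \psi=y+\sum_{i=1}^D\lambda^ip_i(y),\qquad \deg p_i\leq i+1,
\]
with composition in $y$ modulo $\lambda^{D+1}$. This is a simply
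connected nilpotent Lie group. Its Lie algebra consists of the vector
fields $\sum\lambda^ip_i(y)$ with the same degree bounds, and its
exponential is the formal time-one flow. The \emph{unit cube} of $G_D$
is the set where all coefficients of the $p_i$ lie in $[-1,1]$.

For a small $\rho>0$, an underline denotes the polynomial obtained by
setting $\lambda=\rho$. By Taylor's theorem in $\lambda$, this
substitution respects compositions, inverses, brackets, and time-one
flows up to errors $O(\rho^{D+1})$, uniformly on bounded subsets of the
group and bounded intervals. All norms on polynomials of bounded degree
are equivalent. Hence, on bounded sets and up to the same errors, left
and right multiplication, inversion, and the logarithm change the
distance $\norm{\ev\psi-\ev\psi'}$ by at most a constant factor. Also
\begin{equation}\label{eq:flow}
 \ev\psi(y)-y=(1+O(\rho))\,\ev{\log\psi}(y)+O(\rho^{D+1}).
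\end{equation}
For a random $\psi\in G_D$ with independent copies $\psi_i$, put
\[
 \widetilde\Theta(r)=\int_{-1}^1\PP\bigl(
 |\ev{\psi_1\psi_0^{-1}\psi_2}(y)-\ev{\psi_2\psi_0^{-1}\psi_1}(y)|\leq r\bigr)\,dy.
\]

\begin{proposition}[Growth]\label{prop:growth}
Given $\kappa\in(0,1]$, there are $c>0$ and integers $D\geq3$, $n$ such
that the following holds when $\rho$ is small and
$\rho^D\leq\delta\leq\rho^{D-2}$. Let $\psi$ be a random element of a
subset $E$ of the unit cube of $G_D$, and suppose that
\begin{equation}\label{eq:nonclosure}
 \widetilde\Theta(r)\leq\rho^{-27}r^\kappa\qquad(r\geq\delta).
\end{equation}
Then $\N_\delta\bigl(\ev{(EE^{-1})^n}\bigr)\geq\delta^{-1-c}$.
\end{proposition}

The proof occupies this section. We choose $D$ last, large in terms of
$\kappa$. The symbol $o(1)$ denotes a nonnegative exponent at most
$C_\kappa/D$. Thus $\rho^{C_\kappa}=\delta^{o(1)}$, and constants depending on $D$
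can be absorbed into such factors.

Let $\V=\{\ev{\log\omega}:\omega\in(EE^{-1})^2\}$. These polynomials
have norm $O(\rho)$. Let $L_n$ be the set of signed sums of at most $n$
iterated brackets, each of length between $1$ and $n$, of elements of
$\V$. Call a polynomial \emph{available} if it belongs to $L_n$ for
some $n$ bounded in terms of $\kappa$ and $D$.

By the Mal'cev correspondence \cite[Chapters~9--10]{Khukhro}, for each
Lie polynomial $u$ with integer coefficients there is an integer
$q\geq1$ such that $\exp(q\,u(\log\omega_1,\dots,\log\omega_j))$ is a
fixed group word in $\omega_1,\dots,\omega_j\in G_D$. It therefore
suffices to find a set of available polynomials whose
$\delta$-covering number is at least $\delta^{-1-c}$, for some $c>0$.

\subsection{Nonconcentration}
Write $L_n(y)$ for the set of values at $y$ of the members of $L_n$.

\begin{lemma}\label{lem:values}
For all $y_0\in[-1,1]$ outside a set of measure $O(\rho)$,
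\[
 \N_r(L_D(y_0))\geq\delta^{o(1)}r^{-\kappa/2}\qquad(\delta\leq r\leq1).
\]
\end{lemma}
\begin{proof}
Put $O_y=\{\ev\omega(y):\omega\in E\}$. With probability at least
$\N_r(O_y)^{-2}$, the three numbers $\ev\psi_i(y)$ are within $r$ of each
other. For $r\geq\delta$, both compositions in $\widetilde\Theta$ then
equal $\ev\psi_0(y)+O(r)$. By \eqref{eq:nonclosure} and Markov's
inequality, outside a set of $y$ of measure $O(\rho)$,
\[
 \N_{\rho^l}(O_y)\geq\rho^{14}\rho^{-l\kappa/2}\qquad(1\leq l\leq D-2).
\]
Fix $\omega_0\in E$, take such a $y$, and put $y_0=\ev\omega_0(y)$. Let
$b_j$ be the largest $\rho^{j+1}$-covering number of a part of $O_y$ of
diameter at most $\rho^j$. Then $\N_{\rho^l}(O_y)\lesssim b_0\cdots b_{l-1}$.

Fix $\ev\omega_*(y)$ in an extremal part, and let $\ev\omega(y)$ range
over that part. By \eqref{eq:flow}, the value at $y_0$ of
$\ev{\log(\omega_0\omega_*^{-1}\omega\omega_0^{-1})}\in\V$ is
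$\ev\omega(y)-\ev\omega_*(y)+O(\rho^{j+1})$. So $\V(y_0)$ contains a set
of diameter $O(\rho^j)$ with $\rho^{j+1}$-covering number $\gtrsim b_j$.
Adding these sets and using \eqref{eq:stack} proves the claim for
$r=\rho^l$. The other values of $r$ cost at most a factor $\rho$.
\end{proof}

Fix $\omega_0\in E$, and consider the random field
$\mathbf v=\ev{\log(\psi\omega_0^{-1})}\in\V$.

\begin{lemma}\label{lem:lines}
Let $r\geq\delta$. Let $v_*,b$ be polynomials of bounded degree with
$\norm{v_*}\leq1$, $\norm b=1$ and $\dist([v_*,b],\R b)=O(r)$. Then, for
each fixed $C$,
\[
 \PP\bigl(\dist(\mathbf v-v_*,\R b)\leq Cr\bigr)\lesssim\rho^{-9}r^{\kappa/3}.
\]
\end{lemma}
\begin{proof}
Suppose that the event occurs for each of $\psi_0,\psi_1,\psi_2$. All
iterated brackets of length at least two of the corresponding fields lie
in $\R b+O(r)$. By the Baker--Campbell--Hausdorff formula, so do
$\ev{\log(\psi_1\psi_0^{-1})}$ and $\ev{\log(\psi_2\psi_0^{-1})}$. Hence
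$\psi_1\psi_0^{-1}$ and $\psi_2\psi_0^{-1}$ commute up to $O(r)$. The
cube of the probability is thus at most $\widetilde\Theta(C'r)$.
\end{proof}

For polynomials of bounded degree,
\begin{equation}\label{eq:norms}
\begin{gathered}
 \norm{uv}\asymp\norm u\norm v,\qquad
 \norm{[u,v]}\asymp\norm u\dist(v,\R u),\\
 \norm{W(u,v,w)}\asymp\norm{[u,v]}\dist(w,\R u+\R v).
\end{gathered}
\end{equation}
These follow by orthonormalization and compactness, since independent
polynomials have a nonzero Wronskian. Lemma~\ref{lem:lines}, used twice
with $v_*=0$, now provides $v_1,v_2\in\V$ such that
\begin{equation}\label{eq:pair}
 w=[v_1,v_2]\quad\text{satisfies}\quad\norm w\geq\delta^{o(1)}.
\end{equation}
In particular $\norm{\theta_1v_1+\theta_2v_2}\geq\delta^{o(1)}\max_i|\theta_i|$.
Put $c_1=\frac14\epsilon'(\kappa/13,1/100)$, with $\epsilon'$ as in
Lemma~\ref{lem:ring}. There are two cases.

\subsection{Three independent fields}
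Suppose that $\norm{W(v_1,v_2,v_3)}\geq\delta^{2c_1}$ for some
$v_3\in\V\cup\{w\}$. We use the identity
\begin{equation}\label{eq:triple}
 \sum_{\pi\in S_3}\operatorname{sgn}(\pi)\,
 [u_{\pi1},[u_{\pi2},[u_{\pi3},u]]]=-2\,W(u_1,u_2,u_3)\,u.
\end{equation}
To verify it, note that the left side is alternating in $u_1,u_2,u_3$
and contains three derivatives in all. It must be a constant multiple of
$W(u_1,u_2,u_3)u$, and the choice $(u_1,u_2,u_3,u)=(1,y,y^2,1)$ gives the
constant.

Choose $y_0$ as in Lemma~\ref{lem:values} at which the moduli of both
$v_1$ and $W(v_1,v_2,v_3)$ are comparable to their norms. Let $S$ be the
set of values at $y_0$ of the polynomials $2W(u,v_i,v_j)$ with
$u\in L_D$ and $i,j\leq3$. By Cramer's rule,
\[
 W(v_1,v_2,v_3)u=W(u,v_2,v_3)v_1+W(v_1,u,v_3)v_2+W(v_1,v_2,u)v_3.
\]
Therefore $\N_r(S)^3\gtrsim\N_{r\delta^{-2c_1}}(L_D(y_0))$, which yields
$\N_r(S)\geq r^{-\kappa/13}$ for $\delta\leq r\leq\delta^{4c_1}$.

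Put $\beta=\delta^{1/100}$. By Lemma~\ref{lem:ring} and
\eqref{eq:triple}, for every $|\theta|\leq\beta$ there is a polynomial
$m_\theta$ of norm $O(1)$ such that $|m_\theta(y_0)-\theta|\leq\delta$
and multiplication by $m_\theta$ preserves availability. We may take
$m_{-\theta}=-m_\theta$. We claim that there is an available $u$ with
\begin{equation}\label{eq:vanishing}
 u(y_0)=O(\delta),\qquad\norm u\geq\delta^{1/5}.
\end{equation}

If some defect $m_\theta+m_{\theta'}-m_{\theta+\theta'}$ has norm at
least $\delta^{1/10}$, its product with $v_1$ will do. Otherwise put
$R(\theta)=m_\theta-(\theta/\beta)m_\beta$. Then
$2R(\theta)=R(2\theta)+O(\delta^{1/10})$ on $[0,\beta/2]$, and
$R(\theta)=-R(\beta-\theta)+O(\delta^{1/10})$ on $[0,\beta]$. Taking
suprema gives $\norm{R(\theta)}=O(\delta^{1/10})$. Choose
$\theta_1,\theta_2$ with $\max_i|\theta_i|=\beta$ and
$\theta_1v_1(y_0)+\theta_2v_2(y_0)=0$. Then
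\[
 u=m_{\theta_1}v_1+m_{\theta_2}v_2
  =\beta^{-1}m_\beta\,(\theta_1v_1+\theta_2v_2)+O(\delta^{1/10})
\]
satisfies \eqref{eq:vanishing}, by \eqref{eq:norms} and
$\norm{m_\beta}\geq\beta/2$.

Now consider the available fields $m_\theta v_1+m_{\theta'}u$, where
$\theta$ and $\theta'$ run through progressions in $[0,\beta]$ of steps
$\delta^{0.99}$ and $\delta^{1/2}$. Fields with different $\theta$ are
$\delta$-separated at $y_0$. Fields with the same $\theta$ and different
$\theta'$ differ in norm by $\gtrsim\delta^{1/2}\delta^{1/5}$. There are
more than $\delta^{-1.4}$ of them, which settles this case.

\subsection{The affine case}
Suppose now that $\norm{W(v_1,v_2,v)}<\delta^{2c_1}$ for all
$v\in\V\cup\{w\}$. Put
\[
 c_2=\kappa c_1^2/30,\qquad c_3=\kappa c_1c_2/120,\qquad
 e_1=\delta^{c_1},\qquad e_2=\delta^{c_2}.
\]
By \eqref{eq:norms}, all these $v$ lie within $e_1^2\delta^{-o(1)}$ of the
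plane $\R v_1+\R v_2$. Let $\pi$ be the $L^2[-1,1]$-orthogonal projection
onto this plane, and put $b=\pi w/\norm{\pi w}$. Brackets of elements of
the plane are multiples of $w$, so we may define a linear functional
$a$ by $[\pi u,b]=a(u)\,w/\norm w$. Then $a(b)=0$,
$|a(u)|\asymp\dist(\pi u,\R b)$, and
\begin{equation}\label{eq:affine}
 w/\norm w=b+O(e_1),\qquad [v,b]=a(v)b+O(e_1)\quad(v\in\V).
\end{equation}
If $v,v_*\in\V$ and $|a(v)-a(v_*)|\leq r$ with $r\geq e_1$, then
$\dist(v-v_*,\R b)\lesssim r$. Lemma~\ref{lem:lines} therefore gives
\begin{equation}\label{eq:dilations}
 \N_r(a(\V))\geq\delta^{o(1)}r^{-\kappa/3}\qquad(e_1\leq r\leq1).
\end{equation}

For large $D$, Lemma~\ref{lem:ring} applies to $a(\V)$ at scale $e_1$,
with exponents $\kappa/4$ and $c_3$. In the expression that approximates
$\theta$, replace each factor $a(v)$ by the operator $[v,\cdot]$. For
$|\theta|\leq\delta^{c_3}$ this produces a bounded linear operator
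$Q_\theta$ that preserves availability and satisfies
\begin{equation}\label{eq:Q}
 Q_\theta b=\theta b+O(e_1),\qquad Q_\theta w=\norm w(\theta b+O(e_1)).
\end{equation}
Let $X_0=\{v+Q_\theta w:v\in\V,\ |\theta|\leq\delta^{c_3}\}$. Since
$a(Q_\theta w)=O(e_1)$, we obtain from \eqref{eq:dilations} and
\eqref{eq:Q} that
\begin{equation}\label{eq:top}
 \N_{e_1}(X_0)\geq\delta^{c_3+o(1)}e_1^{-1-\kappa/3}.
\end{equation}
This is the required gain, but at scale $e_1$. It remains to carry it
down to scale $\delta$.

The identity $v_2[v_1,u]-v_1[v_2,u]=wu$ shows that one of the two
brackets $[v_i,u]$ has norm between $\delta^{o(1)}\norm u$ and
$\rho^{1/2}\norm u$. Let $r\in(\delta,e_1]$. Starting from $v_1$ and
iterating at most $2D$ times, we find an available $u$ with
$\delta^{o(1)}r\leq\norm u\leq r$. We define a smaller scale $r'$ and an
available set $Y$ of diameter $O(r)$ as follows.

If $\dist(u,\R b)\leq e_2\norm u$, then
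$Q_\theta u=\norm u(\pm\theta b+O(e_2))$, with a sign independent of
$\theta$. Take $Y=\{Q_\theta u\}_\theta$ and $r'=\max(e_2r,\delta)$. Then
\[
 \N_{r'}(Y)\geq\delta^{c_3+o(1)}\,r/r'.
\]
Otherwise $\norm{[b,u]}\gtrsim e_2\norm u$, and
$[Q_\theta w,u]=\norm w\bigl(\theta[b,u]+O(e_1\norm u)\bigr)$. Take
$Y=\{[Q_\theta w,u]\}_\theta$ and $r'=\max(e_1r,\delta)$. Then
\[
 \N_{r'}(Y)\geq\delta^{c_2+c_3+o(1)}\,r/r'.
\]

Start at $r=e_1$ and repeat until the scale is $\delta$. There are at
most $1+1/c_2$ steps, of which at most $1/c_1$ are of the second kind. By
\eqref{eq:stack} and \eqref{eq:top}, the sum of $X_0$ and all the sets
$Y$ has $\delta$-covering number at least $\delta^{-1-c}$, where
\[
 c=\frac{\kappa c_1}3-\frac{c_2}{c_1}-\frac{2c_3}{c_2}-o(1)\geq\frac{\kappa c_1}4
\]
for large $D$. This proves Proposition~\ref{prop:growth}.\qed

\section{Bounded-input smoothing by a random-walk argument}\label{sec:walk}

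We prove Theorem~\ref{thm:random}. Take $c,D,n$ from
Proposition~\ref{prop:growth} and put $m=D+2$. We choose $\epsilon>0$
small in terms of these numbers, and then $\sigma$ small in terms of
$\epsilon$. Normalize $|f|,|g|\leq1$. The left side of \eqref{eq:random}
is at most $2A$, so we may assume that $N$ is large and $A\leq N^\sigma$.
Suppose, for a contradiction, that it exceeds $N^{-\sigma}$.

\subsection{Localization}
Put $\rho=N^{-1/(D+1)}$ and $\beta=N^{-4\sigma}$. Divide the $y$-axis into
intervals of length $2\rho^2$. Discard those within $10\rho^2$ of an
endpoint of $I$, and freeze $\chi$ on the others. The total error is
$O(A\rho^2)$. By pigeonholing there are a fixed interval, with center
$y_*$, and an event of probability at least $N^{-3\sigma}$ on which this
interval is retained and the mean of $f(\phi)g$ over it has modulus at
least $N^{-3\sigma}$. On a subevent of probability at least $\rho^7$ we
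also have
\[
 |\phi(y_*)-b_*|\leq\rho^4,\qquad|\phi'(y_*)-a_*|\leq\rho^2,
\]
with fixed numbers $b_*$ and $a_*$, $A^{-1}\leq|a_*|\leq A$. Condition on
this subevent. By Taylor's theorem there is a random $\psi$ in the unit
cube of $G_D$ such that
\[
 \frac{\phi(y_*+\rho^2y)-b_*}{a_*\rho^2}=\ev\psi(y)+O(\rho^{D+1})
 \qquad(|y|\leq10).
\]
Indeed, the affine part of the left side is $y+O(A\rho^2)$, and the
coefficient of $y^j$, $j\geq2$, has modulus at most
$A^2\rho^{2j-2}\leq\rho^{j-1}$.

Replace $f$ by $f(b_*+a_*\rho^2\,\cdot)$ and $g$ by $g(y_*+\rho^2\,\cdot)$.
The new $f$ has the frequency support in Lemma~\ref{lem:count}, with
\[
 \delta=(N|a_*|\rho^2)^{-1}\in[\rho^D,\rho^{D-2}].
\]
It is $O(\delta^{-1})$-Lipschitz, so an error $O(\rho^{D+1})$ in its
argument costs $O(\rho)$. We conclude that
\begin{equation}\label{eq:localized}
 \Bigl|\int_{-1}^1f(\ev\psi(y))g(y)\,dy\Bigr|\geq\beta,\qquad
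 \widetilde\Theta(r)\leq\rho^{-21}\rho^{-2}Ar^\kappa\leq\rho^{-24}r^\kappa
 \quad(r\geq\delta).
\end{equation}

\subsection{Iterated composition}
Let $\Psi_k$ be a product of $k$ independent copies of
$\psi_1\psi_0^{-1}$. Its distribution is invariant under inversion. Choose
a unimodular $\zeta_\psi$ that makes the integral in
\eqref{eq:localized} positive. On $L^2[-1,1]$, with functions extended by
zero, define $Tu=\E[\zeta_\psi\,u\circ\ev\psi]$. Then
$\norm{Tf}_2\geq\beta/2$, and the spectral theorem gives
$\langle(T^*T)^kf,f\rangle\geq(\beta/4)^{2k}$. When this expression is
expanded, the Jacobians are $1+O_k(\rho)$, and the truncations affect a
set of measure $O_k(\rho)$. Hence
\[
 \E\Bigl|\int_{-1}^1f(\ev\Psi_k(y))\overline{f(y)}\,dy\Bigr|
 \geq(\beta/4)^{2k}-O_k(\rho).
\]

Tile the space of polynomials of degree at most $D+1$ by cubes $Q$ of
side $\delta$, and set $q_k=\sum_Q\PP(\ev\Psi_k\in Q)^2$. By
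Lemma~\ref{lem:count} and Cauchy--Schwarz, if $\sigma$ is small enough,
\[
 \delta^{1+\epsilon}\leq q_k\leq1\qquad(k\leq2^{\lceil2/\epsilon\rceil}).
\]
Consequently some $k$ in this range satisfies
\begin{equation}\label{eq:stall}
 q_{2k}\geq\delta^\epsilon q_k,\qquad M:=q_k^{-1}\leq\delta^{-1-\epsilon}.
\end{equation}

\subsection{A set of slow growth}
We now follow the noncommutative Balog--Szemer\'edi--Gowers argument
\cite{BG,Tao}. We give the details because our distance is only a
pseudometric. For words of bounded length, write $\omega\sim\omega'$ if
$\norm{\ev\omega-\ev\omega'}=O(\delta)$. This relation is preserved by
products and inverses, with a change of constant. Write $X\lessapprox Y$
for $X\leq\delta^{-C\epsilon}Y$, where $C$ depends only on $n$.

Choose one word $\omega$ from each cube charged by $\ev\Psi_k$, and let
$p(\omega)$ be the probability of that cube. Then $\norm p_2^2=M^{-1}$,
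and \eqref{eq:stall} gives
\[
 \sum_{\omega_1^{-1}\omega_2\sim\omega_3^{-1}\omega_4}
 p(\omega_1)p(\omega_2)p(\omega_3)p(\omega_4)\geq\delta^\epsilon M^{-1}.
\]
Any three of the variables determine the fourth up to $O(1)$ choices.
The quadrilinear form is therefore bounded by a constant times the
$\ell^1$ norms of any two factors and the $\ell^2$ norms of the other two.
The part of $p$ above $\delta^{-3\epsilon}/M$ has $\ell^1$ norm at most
$\delta^{3\epsilon}$. The part below $\delta^{3\epsilon}/M$ has $\ell^2$
norm at most $\delta^{3\epsilon/2}M^{-1/2}$. Both may be discarded. The
set $X$ of remaining words has $|X|\lessapprox M$ and contains
$\gtrapprox M^3$ such quadruples.

It follows that there are $\lessapprox M$ cubes which together contain
$\ev{\omega^{-1}\omega'}$ for $\gtrapprox M^2$ pairs in $X\times X$. Regard
these pairs as the edges of a bipartite graph. By the usual lemma on
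paths \cite{Gowers}, there is $X'\subset X$ with $|X'|\gtrapprox M$, any
two elements of which are joined by $\gtrapprox M^3$ paths of length four.
For given endpoints, the four cubes attached to a path determine it up to
$O(1)$ choices. They also determine the quotient of the endpoints up to
$\sim$. Hence
\begin{equation}\label{eq:doubling}
 \N_\delta(\ev{X'^{-1}X'})\lessapprox M^4/M^3=M.
\end{equation}
By Cauchy--Schwarz, $X'$ contains $\gtrapprox M^3$ quadruples with
$\omega_1^{-1}\omega_2\sim\omega_3^{-1}\omega_4$, that is, with
$\omega_3\omega_1^{-1}\sim\omega_4\omega_2^{-1}$. Call a word \emph{rich}
if it is $\sim\omega\omega'^{-1}$ for $\gtrapprox M$ pairs in
$X'\times X'$. Then there are $\omega_0\in X'$ and $X''\subset X'$ with
$|X''|\gtrapprox M$ such that all elements of $X''\omega_0^{-1}$, and
their inverses, are rich.

A product of $2n$ rich words can be written, up to $\sim$, as
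\[
 \omega_1\,(\omega_1'^{-1}\omega_2)\cdots(\omega_{2n-1}'^{-1}\omega_{2n})\,\omega_{2n}'^{-1}
\]
in $\gtrapprox M^{2n}$ ways. For given rich words, the cubes of these
$2n+1$ factors determine the representation up to $O(1)$ choices. By
\eqref{eq:doubling} there are $\lessapprox M^{2n+1}$ tuples of cubes, and
each determines the product up to $\sim$. So the set of all such
products has $\delta$-covering number $\lessapprox M$.

With probability $\gtrapprox1$, the word $\Psi_k$ is $\sim$ an element of
$X''$. Freeze all its letters except the first. We obtain a subset $E$ of
the unit cube with $\PP(\psi\in E)\gtrapprox1$ such that every element of
$EE^{-1}$ is $\sim$ a product of two rich words. If $\epsilon$ is small
enough, then
\[
 \PP(\psi\in E)\geq\rho,\qquad
 \N_\delta\bigl(\ev{(EE^{-1})^n}\bigr)\leq\delta^{-C\epsilon}M<\delta^{-1-c}.
\]
By \eqref{eq:localized}, the distribution of $\psi$ conditioned on $E$
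satisfies \eqref{eq:nonclosure}. This contradicts
Proposition~\ref{prop:growth}, and Theorem~\ref{thm:random} is proved.\qed

\section{Analytic families and translation differences}\label{sec:completion}

Choose a finite union $Z\subset\Omega$ of compact boxes and a compact
interval $J_0\subset J$ with $\operatorname{supp}\chi\subset Z\times J_0$.
If $K\subset J_0$ is an interval on which neither
$\partial_s\gamma_i(z,\cdot)$ vanishes, we say that $z$ is \emph{regular
on $K$} and put
\[
 \phi_z=\gamma_1(z,\cdot)\circ\bigl(\gamma_2(z,\cdot)|_K\bigr)^{-1}.
\]
After a dilation of the second variable, all these maps have domains in
$[-1,1]$.

All sets and functions built below from $\gamma|_{Z\times J_0}$ are
globally subanalytic; we call them \emph{definable}. We use three facts
\cite{DM}. The members of a definable family have a bounded number of
connected components. A definable subset of $Z$ on which $x$ takes
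infinitely many values contains an analytic arc on which $x$ is
nonconstant. A positive definable function of $\beta>0$ is at least
$\beta^C$ for some $C$ and all small $\beta$.

\subsection{Uniform control of the closure probability}
Assume in this subsection that $\gamma$ is not resonant.

\begin{lemma}\label{lem:grid}
There are integers $n_1,n_2$ for which the following configuration does
not exist: points $z_0$, $z_1,\dots,z_{n_1}$, $z_1',\dots,z_{n_2}'$ of
$Z$, regular on a common open interval $K$, with $x_1,\dots,x_{n_1}$
distinct and $x_1',\dots,x_{n_2}'$ distinct, and a nonempty open interval
$Y$ on which both sides of
\begin{equation}\label{eq:grid}
 \phi_{z_i}\phi_{z_0}^{-1}\phi_{z_j'}=\phi_{z_j'}\phi_{z_0}^{-1}\phi_{z_i}
\end{equation}
are defined and equal for all $i,j\geq1$.
\end{lemma}
\begin{proof}
Suppose it exists. The regular points $z'$ that satisfy \eqref{eq:grid}
on $Y$ for every $i$ form a member of a definable family which depends
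only on $n_1$. If $n_2$ is large in terms of $n_1$, this set contains an
analytic arc $z(\theta)$ with $x(\theta)$ nonconstant. If
$\partial_\theta\phi_{z(\theta)}$ vanishes identically, then the curve
does not move along the arc, and \eqref{eq:resonance} holds locally with
$F(u)=u$ and $G=-\phi_{z(\theta)}$. So for some $\theta$ the analytic
function
\[
 V=\partial_\theta\phi_{z(\theta)}/\phi_{z(\theta)}'
\]
is not identically zero. Shrink $Y$ so that $V$ has no zero on it.

Write $H_z=\phi_{z_0}^{-1}\phi_z$. Differentiate
$\phi_{z_i}\phi_{z_0}^{-1}\phi_{z(\theta)}=\phi_{z(\theta)}H_{z_i}$ in
$\theta$ and in $y$, and divide the results. This shows that
\begin{equation}\label{eq:invariant}
 V\circ H_z=H_z'\,V\quad\text{on }Y
\end{equation}
for $z=z_1,\dots,z_{n_1}$. The function $V$ is determined by $K$,
$z(\theta)$ and $\dot z(\theta)$. Hence the regular points $z$
satisfying \eqref{eq:invariant} form a member of a definable family which
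does \emph{not} depend on $n_1$. For large $n_1$ this set also contains
an analytic arc on which $x$ is nonconstant. Let $B,\widetilde B$ be
primitives of $1/V$ near a point of $Y$ and near its image under $H_z$. By
\eqref{eq:invariant}, $\widetilde B(H_z(y))-B(y)$ is independent of $y$
along a subarc. This is a resonance, with
$F=\widetilde B\circ\phi_{z_0}^{-1}$ and $G=-B$.
\end{proof}

\begin{lemma}\label{lem:closure}
For each $\alpha>0$ there is $\kappa\in(0,1]$ with the following property.
Let $z=(x,t)$ be a random point of $Z$ such that the law of $x$ is
$\alpha$-Frostman. Let $K\subset J_0$ be a compact interval and
$0<\beta<1$. Put $\phi=\phi_z$ if $|\partial_s\gamma_i(z,\cdot)|\geq\beta$
on $K$ for $i=1,2$, and let $\phi$ have empty domain otherwise. Then
\[
 \Theta(r)\leq C\beta^{-1}r^\kappa\qquad(r>0),
\]
where $C$ depends on the law of $z$ only through the Frostman constant.
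\end{lemma}
\begin{proof}
Consider configurations as in Lemma~\ref{lem:grid}, but with closed
intervals and without the equalities \eqref{eq:grid}. Require that $|Y|$,
the quantities $|\partial_s\gamma_i|$, and the mutual distances of the
$x_i$ and of the $x_j'$ all be at least $b$. These configurations form a
compact set. The largest discrepancy in \eqref{eq:grid}, over $i$, $j$
and $Y$, is continuous on this set, and it is positive by
Lemma~\ref{lem:grid}. Its minimum is definable in $b$, and so is
$\gtrsim b^{C_1}$ for some $C_1$.

Now choose $z_0,z_i,z_j'$ independently, and put
$\vartheta=\Theta(r)^{n_1n_2}$. Apply H\"older's inequality twice, with
$(z_0,y)$ fixed, and then integrate. It follows that the set of $y$ at
which all $n_1n_2$ discrepancies are defined and at most $r$ has expected
measure $\gtrsim\vartheta$. This set has boundedly many components. So,
with probability $\gtrsim\vartheta$, it contains an interval of length
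$\gtrsim\vartheta$. If $c'$ is small, the probability that two of the
$x$-coordinates are within $c'\vartheta^{1/\alpha}$ of each other is
smaller than this. Therefore
$r\gtrsim\min(\beta,\vartheta,\vartheta^{1/\alpha})^{C_1}$. Since
$\Theta\leq2$, the claim follows for small $\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Assume (a). We first show that there is $\eta\in(0,1)$ such that
\begin{equation}\label{eq:frequency}
 \int\M(f,g)\,d\mu\leq CN^{-\eta}\norm f_\infty\norm g_\infty
\end{equation}
whenever $N\geq1$ and one of $\widehat f,\widehat g$ is supported in
$\{N\leq|\xi|\leq4N\}$. By symmetry, let it be $\widehat f$. Normalize
$|f|,|g|\leq1$. We may assume that $\mu$ is carried by the projection of
$Z$. It suffices to bound $\int|\A_{t(x)}(f,g)(x)|\,d\mu(x)$ uniformly
over measurable selectors with $z=(x,t(x))\in Z$.

Divide $J_0$ into intervals $K$ of length comparable to $\beta$. By
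compactness and analyticity there is $l$ such that
$\sum_{1\leq j\leq l}|\partial_s^j\gamma_i|\gtrsim1$ on $Z\times J_0$. The
standard sublevel estimate gives $c_0>0$ with
\begin{equation}\label{eq:sublevel}
 \bigl|\{s\in J_0:\min_i|\partial_s\gamma_i(z,s)|\leq C\beta\}\bigr|
 \lesssim\beta^{c_0}\qquad(z\in Z).
\end{equation}
Thus the intervals on which some $|\partial_s\gamma_i(z,\cdot)|$ drops
below $\beta$ contribute $O(\beta^{c_0})$. On every other interval
substitute $y=\gamma_2(z,s)$. For each fixed $K$,
Lemma~\ref{lem:closure} shows that Theorem~\ref{thm:random} applies with
$A=C\beta^{-C}$ and with $\kappa$ independent of $\beta$. The total is
$O(\beta^{c_0}+\beta^{-C}N^{-\sigma})$. Taking $\beta$ to be a small power
of $N^{-1}$ proves \eqref{eq:frequency}.

The Littlewood--Paley piece of $(I-\tau_h)f$ at frequency $2^j$ is bounded
by $C\min(1,2^j|h|)\norm f_\infty$, and the low-frequency piece by
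$C\min(1,|h|)\norm f_\infty$. The partial sums converge boundedly almost
everywhere, so the corresponding averages converge. Since
$\sum_{j\geq0}2^{-j\eta}\min(1,2^j|h|)\lesssim|h|^\eta$, we obtain (b).

Conversely, suppose that \eqref{eq:resonance} holds. Choose
$(\theta_0,s_0)$ at which $\dot x\neq0$ and $F'(u_0)\neq0$, where
$u_0=\gamma_1(z(\theta_0),s_0)$. Let $\chi\geq0$ be positive at
$(z(\theta_0),s_0)$ and supported close to that point. Take
$f=e^{iNF}$ and $g=e^{iNG}$ on the relevant intervals, and
$h=\pi/(NF'(u_0))$. For large $N$, the real part of $(f-\tau_hf)/f$ is at
least one on a fixed neighborhood of $u_0$. The product
$f(\gamma_1)g(\gamma_2)$ is independent of $s$ along the arc. Hence
$\M((I-\tau_h)f,g)(x(\theta))\gtrsim1$ for $\theta$ near $\theta_0$,
uniformly as $h\to0$. Normalized arclength on this piece of $x(\theta)$
is $1$-Frostman, and for $d=1$ it is a multiple of Lebesgue measure on an
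interval.\qed

\subsection{Examples}
The next lemma also holds with the two coordinates exchanged.

\begin{lemma}\label{lem:tangent}
Let $z(\theta)$ be an arc as in \eqref{eq:resonance}. Suppose that, for
some $s_*\in J$ and all $\theta$, we have $\partial_s\gamma_2=0$ and
$\partial_s\gamma_1\neq0$ at $(z(\theta),s_*)$. Then one coordinate of
$\gamma(z(\theta),s_*)$ is independent of $\theta$.
\end{lemma}
\begin{proof}
Otherwise there is $\theta_0$ at which both coordinates have nonzero
derivative. Then $(u,v)=\gamma(z(\theta),s)$ are local coordinates near
$(\theta_0,s_*)$, and hence near almost every point of the
$(\theta,s)$-rectangle. On an open set, the slope
$p=\partial_s\gamma_2/\partial_s\gamma_1$ equals $-F'(u)/G'(v)$, so that
$p\,p_{uv}=p_up_v$. In the variables $(\theta,s)$ this is an identity
between quotients of analytic functions, so it persists near
$(\theta_0,s_*)$. There $p$ is analytic and not identically zero, and the
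identity forces $p=p_1(u)p_2(v)$. Its zero set thus consists of
horizontal and vertical segments. But $p$ vanishes on the curve $s=s_*$,
which is neither horizontal nor vertical.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Along a resonant arc we may use $x$ as the parameter. In (iii) the
tangent is horizontal at $(x,x)$, which contradicts
Lemma~\ref{lem:tangent}. In (ii) it is horizontal at $(x,x\pm t_2)$, so
both $x+t_2$ and $x-t_2$ would be constant. In (i), let $P$ and $Q$ be
points of $\Gamma$ with a horizontal and a vertical tangent. By the
lemma, $dt/dx$ is a nonzero constant $1/k$, and each of $\pm P,\pm Q$ has a
coordinate equal to $k$. Then $P,Q\in\{\pm(k,-k)\}$. This is impossible,
since the tangents at $\pm P$ are horizontal.

Splitting the integral by \eqref{eq:sublevel} shows that
$|\{s\in J_0:\gamma_i(z,s)\in S\}|\lesssim\beta^{c_0}+\beta^{-2}|S|$ for
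every measurable $S$ and $0<\beta<1$. Optimizing gives a positive power
of $|S|$. Together with Cauchy--Schwarz, this yields
$\norm{\M(f,g)}_\infty\lesssim\norm f_{p_0}\norm g_{p_0}$ for some finite
$p_0\geq2$. Let $p,q\geq2p_0$. Linearize the supremum and interpolate this
bound with \eqref{eq:main} for Lebesgue measure on a unit interval $U$,
giving weight $1/r$ to the latter. The resulting input exponent is at most
$2p_0$, so
\[
 \norm{\M((I-\tau_h)f,g)}_{L^r(U)}
 \lesssim|h|^{\eta/r}\norm f_{L^p(U^*)}\norm g_{L^q(U^*)},
\]
where $U^*$ is a fixed enlargement of $U$. The constant is independent of
$U$ by translation invariance. Sum the $r$th powers and use H\"older's
inequality. The second input is treated in the same way.
\end{proof}

\subsection{Pinned sums of squares}
\begin{proof}[Proof of Corollary~\ref{cor:pins}]
For the circles, \eqref{eq:frequency} holds on every compact range of $x$
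and $t>0$. By translation and dilation, the exponent $\eta=\eta(\alpha)$
does not depend on the range. Take $\epsilon=\eta/3$, and let
$\mu_A,\mu_B$ be $(1-\epsilon)$-Frostman measures on $A$ and $B$. Their
smooth truncations $f_j,g_j$ to frequencies at most $2^j$ are
$O(2^{j\epsilon})$ in $L^\infty$.

The exceptional set of $x$ is Borel. If its dimension exceeded $\alpha$,
it would carry a compactly supported $\alpha$-Frostman measure $\mu$. By
\eqref{eq:frequency}, on each compact range of radii,
\[
 \sum_j\int\sup_t\bigl|\A_t(f_{j+1},g_{j+1})-\A_t(f_j,g_j)\bigr|\,d\mu
 \lesssim\sum_j2^{j(2\epsilon-\eta)}<\infty,
\]
where $\A_t$ now denotes the integral over the full circle. So, for
$\mu$-almost every $x$, the functions $t\mapsto t\A_t(f_j,g_j)(x)$ converge
locally uniformly on $(0,\infty)$. Their limit is a continuous density
for the image of $\mu_A\times\mu_B$ under the distance to $(x,x)$. It is
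not identically zero, because $\mu_A\times\mu_B$ has no atom. The set of
distances therefore contains an interval, contrary to the choice of $\mu$.
\end{proof}

\end{document}
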